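# Existence, frequency selection and nonlinear stability of spiral waves on the infinite λ–ω lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** For weak coupling and small nonzero twist, we construct Archimedean spiral waves with any number of arms in λ–ω systems on the infinite square lattice. We determine their exponentially small wavenumber up to a constant factor and describe their far field. We prove that they are nonlinearly stable, with asymptotic phase, against all small bounded perturbations. No symmetry, localization or spectral hypothesis is assumed.

## 1. Introduction

Let $\Lambda=(\mathbb Z+\frac12)^2\subset\mathbb C$, with polar coordinates $r=|x|$ and $\varphi=\arg x$. We study
$$\dot z_x=\alpha\sum_{y\sim x}(z_y-z_x)+z_x\big[\lambda(|z_x|)+i\omega_0+iq\,g(|z_x|)\big],\qquad x\in\Lambda. \tag{1}$$
The functions $\lambda,g$ are smooth and real, normalized by $\lambda(1)=g(1)=0$ and $\lambda'(1)=g'(1)=-1$. The parameter $\alpha$ is the coupling and $q$ is the *twist*. The choice $\lambda(a)=g(a)=(1-a^2)/2$ gives a discrete complex Ginzburg–Landau equation. Conjugation and reflection change the signs of $q$ and of the winding number, so we take both positive.

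For small $\alpha$, equation (1) has plane waves $a(k)e^{i(\Omega t-k\cdot x)}$, where
$$\lambda(a(k))=\alpha(4-2\cos k_1-2\cos k_2),\qquad \Omega=\omega_0+\alpha q\,h(k),\qquad h(k)=\frac{g(a(k))}{\alpha}.$$
The function $h(k)=|k|^2+O(|k|^4)$ is even, and uniformly convex near $0$.

### Previous results

Paullet and Ermentrout constructed stable rotating waves on finite lattices [PE1, PE2]. On the infinite lattice, Bramburger constructed a one-armed vortex of the limiting phase model [B1], and stated its persistence for small $\alpha$ at the unshifted frequency $\omega_0$ [B2]. He asked there about stability and multi-armed waves. His stability theorem [B3] requires zero twist, $\ell^1$ perturbations, and decay hypotheses that are supported for rotating waves by numerics and heuristics.

In the continuum, existence for small twist is classical [KH]. Hagan [H] predicted the wavenumber $Cq^{-1}e^{-\pi/(2mq)}$ for $m$ arms, and Aguareles, Baldomá and Seara proved this [ABS]. These results use a reduction to radial ODEs, which the lattice does not allow.

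Sandstede and Scheel developed the spectral and robustness theory of planar spirals [SS]. Nonlinear stability is known for spectrally stable one-dimensional sources under localized perturbations [BNSZ], and for wave trains under bounded perturbations [dR]. To my knowledge, it has not been proved for any wave-emitting spiral of a reaction–diffusion system on an unbounded planar domain, discrete or continuous.

### Results

**Theorem A (existence and selection).** For each integer $m\ge1$ there are $\alpha_0,q_0,C>0$ with the following property. For $0<\alpha\le\alpha_0$ and $0<q\le q_0$, equation (1) has a solution $Z_xe^{i\Omega t}$ with $\big||Z_x|-1\big|\le C\alpha$ and
$$\Omega=\omega_0+\alpha qk_*^2,\qquad C^{-1}\le q\,k_*\,e^{\pi/(2mq)}\le C. \tag{2}$$
Let $\kappa(x)=\max k\cdot x$, taken over the convex curve $\{h=k_*^2\}$ near $0$. Then
$$Z_x=|Z_x|\exp i\big(m\varphi-\kappa(x)+\beta(\varphi)\log r+b_x\big), \tag{3}$$
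where $\beta$ is smooth and $b$ is bounded. As $r\to\infty$, we have $b_y-b_x\to0$ for $y\sim x$, and $|Z_x|-a(D\kappa(x))\to0$. If $m=1$, then $Z_{ix}=iZ_x$.

Thus the solution has $m$ arms. In each direction it converges to the plane wave of frequency $\Omega$ whose group velocity points radially outward.

**Theorem B (nonlinear stability).** For each of these spirals there are $\varepsilon_1,C,c,\gamma>0$ such that, if $\varepsilon=\|z(0)-Z\|_{\ell^\infty}\le\varepsilon_1$, then the solution of (1) exists for all $t\ge0$ and:

1. $\|z(t)-Ze^{i\Omega t}\|_{\ell^\infty}\le C\varepsilon$ for all $t\ge0$.
2. For some $\vartheta$ with $|\vartheta|\le C\varepsilon$,
$$|z_x(t)-Z_xe^{i(\Omega t+\vartheta)}|\le C\varepsilon\, e^{\gamma|x|-ct}.$$
3. As $t\to\infty$, $|z_x(t)|\to|Z_x|$ and $z_y(t)/z_x(t)\to Z_y/Z_x$, uniformly over all $x\sim y$.

The frequency shift in (2) is smaller than every power of $q$, but it cannot be omitted.

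**Proposition C.** Let $g=\lambda$ be any real function, $\alpha>0$ and $q\ne0$. Every bounded solution of (1) of the form $Z_xe^{i\omega_0t}$ is constant in $x$.

*Proof.* The equation gives $\operatorname{Im}[(1-iq)\bar Z\Delta Z]=0$. Multiply by $f^2$, with $f$ finitely supported, and sum by parts. Cauchy–Schwarz yields
$$\sum_{x\sim y}(f_x^2+f_y^2)|Z_y-Z_x|^2\le C_q\|Z\|_\infty^2\sum_{x\sim y}(f_y-f_x)^2 .$$
For logarithmic cutoffs $f\to1$, the right side tends to $0$. ∎

This applies to the example $\lambda(R)=a^2-R^2$, $\omega(R)=\text{const}+\alpha\varepsilon'R^2$ of [B2]. So Theorem 3.3 of [B2] is false as stated when $\varepsilon'\neq0$. Theorem A supplies the correct statement for that example.

### Method

Equation (1) has no comparison principle, even after the amplitudes are eliminated. We show that multiplication by one fixed positive kernel restores it for steady states. This is related in spirit to matrix factorizations in numerical analysis [Lo]. Existence then follows from the vanishing discount method [LPV], with explicit barriers modelled on Hagan's formal solution.

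For the evolution, the same kernel makes the phase semigroup positive up to an exponentially small error (Lemma 6). A quadratic substitution then absorbs the nonlinearity, in the role played by the Cole–Hopf transform in [dR].

## 2. The phase equation

An *edge field* is a real function $p_{xy}=-p_{yx}$ on pairs $x\sim y$. We write
$$(\nabla u)_{xy}=u_y-u_x,\qquad(\operatorname{div}p)_x=\sum_{y\sim x}p_{xy},\qquad [p]_x=\sup_{y\sim y'}e^{-|x-y|}|p_{yy'}|.$$
Continuous derivatives are denoted by $D$. A vector $k$ is identified with the field $k\cdot(y-x)$, and $\nabla\varphi$ is the principal increment of the argument.

Let $j$ be the increment of $\log|\cdot|$ along the dual edge, with $\log|0|$ replaced by $0$. With the appropriate orientation, the midpoint rule and the Cauchy–Riemann equations give
$$\operatorname{div}j=0,\qquad j-\nabla\varphi=O(r^{-3}).$$

Constants are fixed in the order $c_0,\eta,\varepsilon_0,\delta,d_0,\alpha_0,q_0$. Through Section 4, constants $C,c>0$ are independent of $\alpha$ and $q$.

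### 2.1 One vortex

We need a version of the vortex of [PE1, B1] with control at infinity.

**Lemma 1.** There are $c_0>0$ and a field $p^v=\nabla\varphi+\nabla u$, invariant under quarter turns, with $\nabla u\in\ell^2$ and $\operatorname{div}\sin p^v=0$. On the four edges surrounding $0$ we have $|p^v|=\pi/2$. On all other edges, $\cos p^v\ge2c_0$.

*Proof.* Consider functions $u$ with $\nabla u\in\ell^2$, $u(ix)=u(x)$, $u(\bar x)=-u(x)$, and $0\le\theta:=\varphi+u\le\pi/4$ on the octant $0<x_2\le x_1$. They vanish on the diagonals, and their gradients form a closed convex subset of $\ell^2$ containing $0$. The field $p=\nabla\varphi+\nabla u$ satisfies $|p|\le\pi/2$.

On this set the functional
$$\sum_{\rm edges}\big(\cos\nabla\varphi-\cos p-j\,\nabla u\big)$$
is continuous and convex. It is at least $c\|\nabla u\|_2^2-C\|\nabla u\|_2$. Indeed, $\sin\nabla\varphi-j\in\ell^2$, while $\nabla u=0$ on the four central edges and $|\nabla\varphi|\le\pi/4$ on the others. So a minimizer exists.

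On the diagonals, $\operatorname{div}\sin p=0$ by symmetry. At an off-diagonal point of the octant, the derivative in $\theta_x$ is $-8(\operatorname{div}\sin p)_x$, which vanishes if $0<\theta_x<\pi/4$. If $\theta_x=0$, all $\sin p_{xy}$ are nonnegative, and minimality forces their sum to vanish.

If $\theta_x=\pi/4$, the same argument forces all $p_{xy}=0$. Moving downward, we would reach the axis, across which $|p|=\pi/2$, a contradiction. Hence $|p|<\pi/2$ off the central edges. Since $p\to0$ at infinity, this bound is uniform. ∎

### 2.2 The kernel

The *cores* are the unit squares centred at $0,d_0,\dots,(m-1)d_0$, where $d_0$ is a large integer. Edges that are not sides of a core are *good*. This subsection also applies when there are no cores.

Each core edge is bypassed by three good edges, and these bypasses are edge-disjoint. So the distance $d$ along good edges satisfies $|x-y|_1\le d(x,y)\le3|x-y|_1$. Set
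$$\eta=\frac{c_0}{200},\qquad K_{xy}=\frac{\eta^{d(x,y)}}{\sum_{y'}\eta^{d(x,y')}} .$$
The matrix $K$ is stochastic and $K_{xx}\ge0.9$, so it is invertible on $\ell^\infty$.

Let $\mathfrak B$ be the Banach algebra of matrices with finite norm
$$\|M\|=\sum_{n\in\mathbb Z^2}\eta^{-4|n|_1}\sup_x|M_{x,x+n}|.$$
Write $\sum^*_y$ for a sum over good edges $xy$, and put
$$\Gamma(v)_x={\sum_y}^*(v_y-v_x)^2,\qquad \Gamma_M(v)_x=\sum_y|M_{xy}|(v_y-v_x)^2.$$
Call $L$ *nearly Markov* if
$$(Lv)_x={\sum_y}^*b_{xy}(v_y-v_x)+(Ev)_x,\qquad c_0\le b_{xy}\le1,\quad E\mathbf 1=0,\quad\|E\|\le\varepsilon_0 .$$
The entries of $E$ may have either sign.

**Lemma 2.** For $M\in\mathfrak B$,
$$K|M|\le\|M\|K\ \text{ entrywise},\qquad K\Gamma_M(v)\le C\|M\|\,K\Gamma(v). \tag{4}$$
If $\varepsilon_0\le1/100$ is small enough, every nearly Markov $L$ satisfies
$$100K_{xy}\le(KL)_{xy}\le CK_{xy}\qquad(x\ne y), \tag{5}$$
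$$K\big(L(v^2)-2vLv\big)\ge\tfrac12c_0K\Gamma(v). \tag{6}$$

*Proof.* The bound $K_{xy}\le\eta^{-d(y,y')}K_{xy'}$ gives the first part of (4). If $|n|_1=l$, then
$$(v_{y+n}-v_y)^2\le3l\sum_{d(y,y')\le3l}\Gamma(v)_{y'}.$$
The $K$-average of the right side is at most $Cl^3\eta^{-3l}K\Gamma(v)$. This gives the second part.

If $y\ne x$, some good neighbour of $y$ is closer to $x$. Therefore
$$(c_0/\eta-4-\varepsilon_0)K_{xy}\le(KL)_{xy}\le(4/\eta+\varepsilon_0)K_{xy},$$
which gives (5). Finally,
$$(L(v^2)-2vLv)_x=\sum_yL_{xy}(v_y-v_x)^2\ge c_0\Gamma(v)_x-\Gamma_E(v)_x,$$
so (6) follows from (4). ∎

### 2.3 Eliminating the amplitude

With $z=ae^{i(\theta+\omega_0t)}$, $p=\nabla\theta$ and $\tau=\alpha t$, equation (1) becomes
$$\begin{aligned}\partial_\tau a_x&=\sum_{y\sim x}(a_y\cos p_{xy}-a_x)+\alpha^{-1}a_x\lambda(a_x),\\ \partial_\tau\theta_x&=\sum_{y\sim x}\frac{a_y}{a_x}\sin p_{xy}+q\alpha^{-1}g(a_x).\end{aligned} \tag{7}$$
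For every edge field $p$, the first right side has a unique zero $a(p)$ with $\|a-1\|_\infty\le10\alpha$. Indeed, adding $\alpha$ times that expression to $a$ defines an $O(\alpha)$-contraction of this ball.

The map $p\mapsto a(p)$ is smooth on $\ell^\infty$, and $a(0)=1$. Its derivative solves
$$\big((I+O_{\mathfrak B}(\alpha))\dot a\big)_x=-\alpha\sum_{y\sim x}a_y\sin p_{xy}\,\dot p_{xy}.$$

Substitute $a(p)$ in the second right side and call the result $F(p)=F^0(p)+qG(p)$. Thus
$$F^0=a^{-2}\operatorname{div}J,\qquad J(p)_{xy}=a_xa_y\sin p_{xy},\qquad G=g(a)/\alpha .$$
Constant fields satisfy $F^0(k)=0$ and $G(k)=h(k)$. A phase configuration with $F(p)\equiv\nu$ gives a solution of (1) with frequency $\omega_0+\alpha\nu$.

Inverting the linearized equation in $\mathfrak B$ gives $|\dot a_x|\le C\alpha\min(1,[p]_x)[\dot p]_x$. With $H=\min(1,[p]_x+[p']_x)$, it follows that
$$\begin{aligned}\alpha^{-1}|a_x(p)-a_x(p')|+|G_x(p)-G_x(p')|&\le CH[p-p']_x,\\ |F^0_x(p)-F^0_x(p')-\operatorname{div}(p-p')_x|&\le CH^2[p-p']_x.\end{aligned} \tag{8}$$
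In particular, $F$ is continuous under bounded pointwise convergence. Moreover,
$$(DF(p)\dot p)_x=\sum_{y\sim x}\cos p_{xy}\,\dot p_{xy}+\big(O_{\mathfrak B}(\alpha+q)\dot p\big)_x, \tag{9}$$
where the remainder acts on the four directional components of $\dot p$.

## 3. Several vortices without twist

**Lemma 3.** For $\delta$ small, $d_0$ large and $\alpha$ small, there is a field
$$p^0=\sum_{l=0}^{m-1}\nabla\varphi(\cdot-ld_0)+\nabla u^0$$
with $F^0(p^0)=0$ and $p^0=m\nabla\varphi+O(r^{-2})$. If $|s-p^0_{xy}|\le\delta$, then $\cos s\ge c_0$ when $xy$ is good, and $|\cos s|\le2\delta$ when $xy$ is a core edge. For $m=1$, the field is invariant under quarter turns.

*Proof.* Let $\Pi=\nabla\Delta^{-1}\operatorname{div}$ be the orthogonal projection onto gradient fields in $\ell^2$. Its null space consists of the divergence-free fields. Its entries are $O((1+|x-y|)^{-2})$, because the potential kernel of $\mathbb Z^2$ is $\frac2\pi\log|x|+\text{const}+O(|x|^{-2})$ [LL, §4.4].

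Put $p_l=p^v(\cdot-ld_0)$ and $p^a=\sum p_l$. For gradient fields $f$ with $\|f\|_2\le\delta/2$, define
$$\mathcal J(f)=\Pi\Big(J(p^a+f)-\sum\sin p_l\Big).$$
We have $p^v\in\ell^4$ and $|\sin\sum p_l-\sum\sin p_l|\le C\sum_{l\ne l'}|p_lp_{l'}|$. Together with (8), this shows that $\|\mathcal J(0)\|_2\to0$ as $d_0\to\infty$ and $\alpha\to0$.

For large $d_0$, on each edge $p^a+f$ is within $\delta$ of the summand $p_l$ with the nearest core. This gives the cosine bounds.

Gradient fields satisfy $\sum_{\rm core}f^2\le3\sum_{\rm good}f^2$. Also $J(p)-\sin p$ is $O(\alpha)$-Lipschitz in $\ell^2$. Hence $\mathcal J$ is Lipschitz and
$$\langle\mathcal J(f)-\mathcal J(f'),f-f'\rangle\ge\tfrac1{10}c_0\|f-f'\|_2^2 .$$
For a small fixed $c$, the map $f\mapsto f-c\mathcal J(f)$ is therefore a contraction of the ball into itself. Its fixed point gives $p^0=p^a+f$ with $\operatorname{div}J(p^0)=0$. Uniqueness gives the symmetry.

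For the decay, write $f^0=\nabla u^0\in\ell^2$. Then $f^0=\Pi w$, where
$$w=p^0-J(p^0)+\sum_l(j-\nabla\varphi)(\cdot-ld_0),\qquad |w|\le C_1[f^0]^3+Cr^{-3}.$$
In particular, $\|w\|_1\le C$. Let $\mu(\rho)$ be the $\ell^2$ norm of $f^0$ on $\{r>\rho\}$. Splitting $w$ at radius $2\rho$ gives
$$\mu(4\rho)\le C_2\mu(\rho)^3+C/\rho,$$
with $C_1,C_2$ independent of $\delta$ and $d_0$.

For large $\rho$ we have $\mu(\rho)\le\delta$, uniformly in $\alpha$. If $C_2\delta^2\le1/8$, iteration gives $\mu(\rho)\le C/\rho$. Hence $w=O(r^{-3})$, and the bound on the entries of $\Pi$ gives $f^0=O(r^{-2})$. ∎

## 4. Existence and frequency selection

### 4.1 A monotone operator

Fix $\rho_0$ so that the cores lie in $\{r<\rho_0/2\}$, $e^{-\rho_0/2}\le\delta/8$, and $|p^0|\le\delta/8$ on edges meeting $\{r\ge\rho_0\}$.

Let $\chi p$ be the edgewise projection of $p$ onto $[p^0-\delta,p^0+\delta]$ on edges with an endpoint in $\{r<\rho_0\}$, and onto $[-\delta,\delta]$ on the other edges. Define
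$$\hat F(p)_x=F(\chi p)_x+{\sum_y}^*(p-\chi p)_{xy},\qquad\mathcal F(u)=K\hat F(p^0+\nabla u).$$
The truncation is inactive if $\|\nabla u\|_\infty\le\delta/2$. In particular, $|\mathcal F(0)|\le Cqr^{-2}$.

Let $u,v$ have bounded gradients. On each edge, the difference of the truncated fields is a fraction in $[0,1]$ of $\nabla(u-v)$. So (9) and Lemma 3 give, for $\delta,\alpha,q$ small,
$$\mathcal F(u)-\mathcal F(v)=KL(u-v). \tag{10}$$
Here $L$ is nearly Markov, with $b_{xy}\in[\cos\delta,1]$ for $r\ge\rho_0+1$. By (5), we obtain the comparison principle
$$u-v\text{ has a global minimum at }x\quad\Longrightarrow\quad\mathcal F(u)_x\ge\mathcal F(v)_x. \tag{11}$$

### 4.2 Barriers

**Lemma 4.** Let $R,M\ge1$, $Mq\le\delta/4$ and $\hat r=\min(r,R)$. Suppose that $|v^{(l)}(r)|\le Mq\hat r^{-11/12-l}$ for $r\ge\frac12$ and $l=0,1,2$. Then $V=-\int_{1/2}^rv$ satisfies
$$F(p^0+\nabla V)=Q[v]+O(Mq\hat r^{-11/4}),\qquad Q[v]=-v'-\frac vr+q\Big(\frac{m^2}{r^2}+v^2\Big),$$
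with a constant independent of $M$ and $R$.

*Proof.* By (8) and $F^0(p^0)=0$, we have $F^0(p^0+\nabla V)=\Delta V+O(Mq\hat r^{-11/4})$. Taylor's formula replaces $\Delta V$ by $-v'-v/r$ within the same error.

Let $k=mD\varphi(x)+DV(x)$. Then $[p^0+\nabla V-k]_x\le C\hat r^{-23/12}$. So (8) gives $G_x=h(k)+O(\hat r^{-11/4})=|k|^2+O(\hat r^{-11/4})$. Finally, $|k|^2=m^2/r^2+v^2$. ∎

Put $\nu_0=q^{-1}e^{-\pi/(mq)}$.

**Lemma 5.** For small $q$ there are functions $V^+,V^-,V^\circ$, with gradients bounded by $Cq$, such that:

* $V^+$ is bounded and $\mathcal F(V^+)\le C_+\nu_0$ everywhere;
* $V^-\to-\infty$ at infinity and $\mathcal F(V^-)\ge c_-\nu_0$ everywhere;
* $V^\circ\to-\infty$ at infinity and $\mathcal F(V^\circ)\ge3C_+\nu_0$ for $r\ge C$.

*Proof.* Fix real $A,B$ with $|A|\ge1$, and take $q$ small depending on them. Set
$$R=e^{\pi/(2mq)-B},\qquad y=\frac Rr\,e^{-A/\sqrt r},\qquad S=\begin{cases}\log(1+y),&A>0,\\ \log y,&A<0,\end{cases}$$
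and $v=\frac mr\cot(mqS)$. When $A<0$, multiply $v$ by a fixed smooth cutoff in $r/R$, equal to $1$ for $r\le R/4$ and to $0$ for $r\ge R/2$. Then $V=-\int v$ is bounded if $A<0$. If $A>0$, then $v\to1/(qR)$, so $V\to-\infty$.

We check the hypothesis of Lemma 4. For $r\le\sqrt R$,
$$rv=m\tan\psi,\qquad\psi=mq\big(B+\log r+Ar^{-1/2}+o(1)\big),\qquad|\psi|\le\pi/3. \tag{12}$$
Here $o(1)$ tends to zero as $q\to0$, together with two derivatives in $\log r$.

For $r\ge\sqrt R$ in the support of $v$, we have $S\ge c\min(1,R/r)$ and $mqS\le\pi/3$. The first two derivatives of $S$ in $\log r$ are $O(S)$. Since $R$ is exponentially large,
$$|v^{(l)}|\le Cq^{-1}\hat r^{-1-l}\le q\hat r^{-11/12-l}. \tag{13}$$
So Lemma 4 applies with $M=C(|A|+|B|)$.

Where there is no cutoff, differentiation gives
$$Q[v]=\frac{qm^2(1+rS')}{r^2\sin^2(mqS)}.$$
If $A>0$, then $1+rS'=\frac1{1+y}+\frac{y}{1+y}\frac A{2\sqrt r}$. Using $(1+y)\log^2(1+y)\le y^2\le R^2/r^2$, we get
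$$Q[v]\ge\frac1{qR^2}+\frac A6\,qr^{-5/2}\mathbf 1_{r\le R}.$$
If $A<0$, then $1+rS'=A/(2\sqrt r)$. Using the first bound in (13) for $r\ge R/4$, we get
$$Q[v]\le\frac C{qR^2}-\frac{|A|}2\,qr^{-5/2}\mathbf 1_{r\le R}.$$

Now apply $K$, using $K_{xx}\ge0.9$ and $K\hat r^{-11/4}\le C\hat r^{-11/4}$. For $r_0\le r\le R$, the term in $r^{-5/2}$ absorbs the error in Lemma 4, with $r_0$ depending only on $|B/A|$. For $r>R$, that error is negligible compared with $1/(qR^2)=e^{2B}\nu_0$. Hence, for $r\ge r_0$,
$$\mathcal F(V)\ge\tfrac12e^{2B}\nu_0\quad(A>0),\qquad\mathcal F(V)\le Ce^{2B}\nu_0\quad(A<0). \tag{14}$$
Taking $A=1$ and $B$ large will give $V^\circ$, once $C_+$ is known.

For the global barriers take $B=-2A$, which fixes $r_0$, and let $\tilde V=V(\max(r,r_0))$. Write $\varsigma=\operatorname{sign}A$. By (12) and (13), for large $|A|$,
$$\varsigma V'\ge c|A|q\ \text{ on }[\tfrac12,r_0+1],\qquad\varsigma V'\ge-Cq\ \text{ everywhere},$$
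with $c,C$ independent of $A$. Thus $\varsigma(\tilde V-V)\ge0$, with equality for $r\ge r_0$. By (11), inequality (14) persists there for $\tilde V$.

If $|x|<r_0$, then for every site $x'$,
$$\varsigma(\tilde V_{x'}-\tilde V_x)\ge c|A|q\mathbf 1_{|x'|\ge r_0+1}-Cq|x'|.$$
So (5) and (10) give $\varsigma\mathcal F(\tilde V)_x\ge(c'|A|-C')q\ge q$ for a large fixed $|A|$. The choice $A>0$ gives $V^-$, and $A<0$ gives $V^+$. ∎

### 4.3 Construction of the spiral

Let $\sigma>0$. By (5) and (10), for large $C$ the map $u\mapsto(\mathcal F(u)+Cu)/(\sigma+C)$ is an order-preserving contraction of $\ell^\infty$. It preserves functions vanishing at infinity. So
$$\sigma u^\sigma=\mathcal F(u^\sigma)$$
has a unique bounded solution. This solution vanishes at infinity, and $\|\sigma u^\sigma\|_\infty\le\|\mathcal F(0)\|_\infty\le Cq$.

*Step 1: the frequency.* Put $\nu_\sigma=\sigma\sup u^\sigma$. Order preservation gives $u^\sigma\le V^+-\inf V^++C_+\nu_0/\sigma$. Applying (11) at a minimum of $u^\sigma-V^-$ gives a lower bound. For small $\sigma$, therefore,
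$$c_-\nu_0\le\nu_\sigma\le2C_+\nu_0 . \tag{15}$$
At a maximum of $u^\sigma$, (11) gives $\nu_\sigma\le\mathcal F(0)\le Cqr^{-2}$. So these maxima stay in a bounded set as $\sigma\to0$.

*Step 2: a local gradient bound.* By (11) and (15), $u^\sigma-V^\circ$ attains its minimum at a point $x$ with $|x|\le C$. There,
$$\sum_{y\ne x}(KL)_{xy}\big[(u^\sigma-V^\circ)_y-(u^\sigma-V^\circ)_x\big]=\mathcal F(u^\sigma)_x-\mathcal F(V^\circ)_x\le Cq.$$
All terms are nonnegative. By (5), for every fixed $\rho$,
$$|\nabla u^\sigma|\le C_\rho\, q\quad\text{on }\{r\le\rho\}. \tag{16}$$

*Step 3: the truncation is inactive.* Let $p=p^0+\nabla u^\sigma$. For a unit lattice vector $\mathsf e$, put $w_x=p_{x,x+\mathsf e}\mathbf 1_{r\ge\rho_0}$.

Outside a fixed ball, the translate of $p$ by $\mathsf e$ equals $p+\nabla w$, and the truncation is translation invariant. Inside that ball, $p$ and $w$ are bounded by (16). So (8) gives
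$$\hat F(p)_{x+\mathsf e}=\hat F(p+\nabla w)_x+O(e^{-r}).$$
Also $\sum_y|K_{x+\mathsf e,y+\mathsf e}-K_{xy}|=O(e^{-r})$, and $\hat F(p)=K^{-1}\sigma u^\sigma$ is uniformly bounded. Subtracting the equations at $x+\mathsf e$ and $x$, we obtain
$$\sigma(w_x-p^0_{x,x+\mathsf e})=(KLw)_x+O(e^{-r})\qquad(r\ge\rho_0),$$
with $L$ as in (10).

Let $f=e^{-r/2}\mathbf 1_{r\ge\rho_0}\le\delta/8$. As $r\to\infty$, $\Delta f\ge(\frac14-o(1))f$. Since $\delta$ and $\varepsilon_0$ are small, $Lf\ge f/5$ for large $r$, and hence $KLf\ge f/10$ for large $r$. So there is $\rho_1$, independent of $\sigma,\alpha,q$, such that
$$\sigma(w_x-p^0_{x,x+\mathsf e})<\big(KL(w+f)\big)_x\qquad(r\ge\rho_1).$$

The function $w+f$ vanishes at infinity. At a positive maximum with $r\ge\rho_1$, the last inequality gives $w+f\le\delta/4$. For $r<\rho_1$, (16) gives $w+f\le\delta/4+Cq$. Hence $w\le\delta/2$ for small $q$. Using all four $\mathsf e$, and (16) on the inner edges, we conclude that $\chi p=p$.

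*Step 4: the limit.* Along a sequence $\sigma\to0$, we have $\nu_\sigma\to\nu$ and $u^\sigma-\max u^\sigma\to u\le0$ pointwise. Then $\mathcal F(u)=\nu$.

From now on $p=p^0+\nabla u$. Since $\chi p=p$ and $K$ is invertible, $F(p)\equiv\nu$. Define
$$Z_x=a_x(p)\exp i\Big(\sum_l\varphi(x-ld_0)+u^0_x+u_x\Big),\qquad k_*=\sqrt{\nu/q}.$$
Then $Ze^{i(\omega_0+\alpha\nu)t}$ solves (1), and (15) gives (2). For $m=1$, uniqueness of $u^\sigma$ gives invariance under quarter turns, so $Z_{ix}=iZ_x$.

## 5. The far field

Constants may now depend on $\alpha$ and $q$. For $\nu'$ near $\nu$, let $\kappa_{\nu'}$ be the support function of the curve $\{qh=\nu'\}$, so that $\kappa=\kappa_\nu$. The normal to this curve at $D\kappa_{\nu'}(x)$ is $x/r$. Thus
$$q\,Dh(-D\kappa_{\nu'}(x))=-c_g(\varphi)\,x/r,\qquad c_g>0. \tag{17}$$

Apply $DF(-D\kappa_{\nu'}(x))$ to the lattice gradient of $y\mapsto-\frac12D^2\kappa_{\nu'}(x)[y-x,y-x]$, and evaluate at $x$. The result has the form $\beta_0(\varphi)/r$. The function $\beta_0$ is smooth, because $DF(k)$ is a convolution whose kernel depends smoothly on $k$ in $\mathfrak B$. Set $\beta=\beta_0/c_g$ and
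$$U^\pm_{\nu'}=-\kappa_{\nu'}+\beta(\varphi)\log r\mp r^{-1/2}.$$

By (8), bounded changes to a field at distance more than $3\log r$ from $x$ change $F_x$ by $O(r^{-3})$. We may therefore expand $F$ in $\ell^\infty$ about the constant field $-D\kappa_{\nu'}(x)$, with an increment of size $O(r^{-1}\log r)$. By (17), only the radial derivative of $m\varphi+\beta\log r\mp r^{-1/2}$ contributes. Hence
$$\hat F(p^0+\nabla U^\pm_{\nu'})=\nu'-c_g\Big(\frac\beta r\pm\frac1{2r^{3/2}}\Big)+\frac{\beta_0}r+O\Big(\frac{\log^2r}{r^2}\Big).$$
The terms in $1/r$ cancel. So, with $R_1$ uniform for $\nu'$ near $\nu$,
$$\mathcal F(U^+_{\nu'})<\nu'<\mathcal F(U^-_{\nu'})\qquad(r\ge R_1). \tag{18}$$

*Lower bound.* Take $\nu'>\nu$. For small $\sigma$ in our sequence, $\mathcal F(u^\sigma)\le\nu_\sigma<\nu'$. By (11) and (18), $u^\sigma-U^-_{\nu'}$ attains its minimum in $\{r<R_1\}$. Letting $\sigma\to0$ and then $\nu'\downarrow\nu$ gives $u\ge U^-_\nu-C$.

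*Upper bound.* Fix $\epsilon\in(0,1)$ and let
$$W=(1-\epsilon)\sqrt{(\kappa-T)^2+\ell^2}.$$
Since $h$ is even and convex near $0$, we have $qh(DW)\le(1-\epsilon)\nu$. Also $D^2W=O(1/\ell)$ for $r\ge\ell/2$. By (8), for $\ell$ large, independently of $T$, we have $\mathcal F(W)<\nu$ on $\{r\ge2\ell\}$.

Since $u\le0$ and $W\to\infty$, the function $u-W$ attains its maximum. By (11), it does so in $\{r<2\ell\}$. Letting $T\to\infty$ gives $u\le-(1-\epsilon)\kappa+C_\epsilon$.

Consequently $u-U^+_{\nu'}\to-\infty$ whenever $\nu'<\nu$. By (18), its maximum lies in $\{r<R_1\}$. Letting $\nu'\uparrow\nu$ gives $u\le U^+_\nu+C$.

Outside a ball, $p^0-m\nabla\varphi$ is a gradient of size $O(r^{-2})$, hence the gradient of a bounded function. This proves (3) with $b$ bounded.

*Convergence of phase differences.* Translate along any sequence of sites tending to infinity with a limiting direction $\hat x$. A subsequence of the fields $p$ converges to $k+\nabla w$, where $k=-D\kappa(\hat x)$. Here $w$ is bounded, $|k+\nabla w|\le\delta$, and $F(k+\nabla w)=\nu$.

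Fix $\mathsf e$ and let $s=\sup_x(w_{x+\mathsf e}-w_x)$. After a further translation and limit, this supremum is attained. By translation invariance and (9), the function $w_{\cdot+\mathsf e}-w$ is annihilated by a nearly Markov matrix without cores. By (5), it is identically $s$. Boundedness of $w$ forces $s=0$.

This holds for all four $\mathsf e$, so the original $w$ is constant. Therefore
$$p_{xy}+D\kappa(x)\cdot(y-x)\to0\qquad(r\to\infty). \tag{19}$$
The amplitude limit follows from (8). This completes the proof of Theorem A. ∎

## 6. Nonlinear stability

### 6.1 An almost positive semigroup

**Lemma 6.** Let $L$ be nearly Markov. Then $P=10(I-L/100)^{-1}-9I$ is stochastic with positive entries, and
$$L=\Psi(P),\qquad\Psi(z)=100\,\frac{z-1}{z+9}.$$
For $\tau\ge0$ we have $\|e^{\tau L}\|_{\infty\to\infty}\le7$, and for bounded $f$,
$$Kf\le0\quad\Longrightarrow\quad e^{\tau L}f\le3e^{-9\tau}\|f\|_\infty. \tag{20}$$
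If there are no cores and $L$ is translation invariant, then also $\|\nabla e^{\tau L}\|_{\infty\to\infty}\le C\tau^{-1/2}$, uniformly in $L$.

*Proof.* Put $\mathcal R=(I-L/100)^{-1}$. Since $\|L\|_{\infty\to\infty}\le9$, we have $\|\mathcal R-I\|_{\infty\to\infty}<1/10$.

By (5), the matrix $K(I-L/100)$ has nonpositive off-diagonal entries and unit row sums. It is therefore $I$ minus a bounded Markov generator, and its inverse $\mathcal Q$ is stochastic. So $\mathcal R=\mathcal QK$ is stochastic with positive entries. The same holds for $P$, and $P_{xx}\ge1/2$.

We can now write
$$e^{\tau L}=\sum_{n\ge0}c_n(\tau)P^n\mathcal QK,\qquad\sum_{n\ge0}c_n(\tau)z^n=\frac{10}{z+9}e^{\tau\Psi(z)} .$$
The Laguerre generating function $\sum\mathsf L_n(s)w^n=(1-w)^{-1}e^{-sw/(1-w)}$, with $w=-z/9$, gives
$$c_n(\tau)=\tfrac{10}9e^{-100\tau/9}\,9^{-n}(-1)^n\mathsf L_n(1000\tau/9).$$
The zeros of $\mathsf L_n$ are the eigenvalues of the symmetric tridiagonal matrix with diagonal $1,3,\dots,2n-1$ and off-diagonal $1,\dots,n-1$. They are therefore less than $4n$. Hence $c_n(\tau)\ge0$ for $n\le27\tau$.

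On $|z|=2$ we have $\operatorname{Re}\Psi\le100/11$, so Cauchy's estimate gives
$$\sum_{n>27\tau}|c_n|\le\tfrac{20}7\,2^{-27\tau}e^{100\tau/11}\le3e^{-9\tau}.$$
Since $\sum c_n=1$, the uniform bound and (20) follow.

In the translation invariant case, let $T$ be a unit shift. From $\mathcal R=\mathcal QK$ we get $\mathcal R_{xy}\ge\eta\mathcal R_{xx}$ for $y\sim x$. So $P=c\frac{I+T}2+(1-c)P'$, with $P'$ stochastic and commuting with $T$.

The binomial estimate $\|(T-I)(\frac{I+T}2)^l\|_{\infty\to\infty}\le C(1+l)^{-1/2}$ then gives $\|(T-I)P^n\|_{\infty\to\infty}\le C(1+n)^{-1/2}$. Cauchy's estimate on $|z|=1/2$ gives $\sum_{n\le\tau}|c_n|\le Ce^{-4\tau}$. These two bounds prove the last claim. ∎

### 6.2 Decoupling

In (7), perturb the amplitude of the spiral by $s$ and its phase by $w$, and put $v=w-qs$. This cancels the term of order $\alpha^{-1}$ in the linearized phase equation. The linearization becomes
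$$\partial_\tau s=(-\alpha^{-1}+A_{11})s+A_{12}v,\qquad\partial_\tau v=A_{21}s+A_{22}v .$$
The $A_{ij}$ are nearest-neighbour matrices, bounded uniformly in $\alpha$ and $q$, and $A_{12}\mathbf 1=A_{22}\mathbf 1=0$. Up to $O_{\mathfrak B}(\alpha+q)$, the matrix $A_{22}$ is $v\mapsto\sum_{y\sim x}\cos p_{xy}(v_y-v_x)$.

By contraction in $\mathfrak B$, solve
$$X=\alpha(A_{11}X+A_{12}-XA_{21}X-XA_{22}),\qquad X\mathbf 1=0.$$
Put $M_0=A_{11}-XA_{21}$ and $L=A_{22}+A_{21}X$, and then solve
$$Y=\alpha(YM_0-LY-A_{21}).$$
Both $X$ and $Y$ are $O_{\mathfrak B}(\alpha)$. Since $\chi p=p$, the matrix $L$ is nearly Markov.

The change of variables $\xi=s-Xv$, $\zeta=v-Y\xi$ is invertible, with entries in $\mathfrak B$. It transforms the full perturbation equation into
$$\partial_\tau\xi=(-\alpha^{-1}+M_0)\xi+N_1,\qquad\partial_\tau\zeta=L\zeta+N_2. \tag{21}$$
For small $\alpha$, the semigroup of the first equation has $\mathfrak B$-norm at most $e^{-\tau}$.

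Set $\mathcal E=\xi^2+\Gamma(\zeta)$. While the perturbation is small,
$$K(|N_1|+|N_2|)\le CK\mathcal E. \tag{22}$$
Indeed, the Taylor remainder in (7) is bounded by a multiple of the sum of the squares of $s_x$, $s_{x+\mathsf e}$ and $w_{x+\mathsf e}-w_x$. Each of these functions has the form $M_1\xi+M_2\zeta$, with $M_i\in\mathfrak B$ and $M_2\mathbf 1=0$. By Cauchy–Schwarz, its square is at most $C(|M_1|\xi^2+\Gamma_{M_2}(\zeta))$. Now apply (4).

Since $K_{xx}\ge0.9$, (22) also bounds $|N_1|+|N_2|$ pointwise by $CK\mathcal E$.

The same construction applies about plane waves with $|k|\le\delta$, uniformly in $k$. The iterations defining $X$ and $Y$ converge uniformly in $\mathfrak B$. So all these matrices are translation covariant, and their entries are continuous under pointwise convergence of the background field.

### 6.3 Proof of Theorem B(1)

Let $\mathfrak m(\tau)=\sup_{[0,\tau]}(\|\xi\|_\infty+\|\zeta\|_\infty)$. From (21),
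$$\begin{aligned}(\partial_\tau-L)(\xi^2+\zeta^2)={}&-2\alpha^{-1}\xi^2+2\xi M_0\xi-L(\xi^2)\\&-\big(L(\zeta^2)-2\zeta L\zeta\big)+2\xi N_1+2\zeta N_2 .\end{aligned}$$
The norms of $M_0$ and $L$ are bounded independently of $\alpha$. By (4), (6) and (22), as long as $\mathfrak m$ is small,
$$K(\partial_\tau-L)(\xi^2+\zeta^2)\le-\tfrac14c_0K\mathcal E .$$

Define
$$\Phi^\pm=\pm\zeta+\mu(\xi^2+\zeta^2),\qquad f^\pm=(\partial_\tau-L)\Phi^\pm.$$
For a large fixed $\mu$, (22) gives $Kf^\pm\le0$. Also $\|f^\pm\|_\infty\le C\mathfrak m^2$. Duhamel's formula and (20) yield
$$\pm\zeta(\tau)\le\Phi^\pm(\tau)\le C\varepsilon+C\int_0^\tau e^{-9(\tau-\tau')}\mathfrak m(\tau')^2\,d\tau'.$$
The first equation of (21) gives $\|\xi(\tau)\|_\infty\le C\varepsilon+C\mathfrak m(\tau)^2$.

Thus $\mathfrak m\le C\varepsilon+C\mathfrak m^2$. By continuity, for small $\varepsilon$ the solution is global and $\mathfrak m\le2C\varepsilon$. ∎

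### 6.4 Proof of Theorem B(2)

We first compute the drift of $P$. Differentiate the solutions $(a(k),\,k\cdot x+qh(k)\tau)$ of (7) with respect to $k$, in a direction $l$. This gives a solution of the linearization about a plane wave with
$$\zeta=l\cdot x+\tau q\,l\cdot Dh(k)+\text{const}.$$
For that background, therefore, $L(l\cdot x)=q\,l\cdot Dh(k)$, and $P$ has drift $qDh(k)/10$.

The Neumann series for $\mathcal R$ converges in the algebra with weight $2^{|n|_1}$, where $L$ has norm at most $13$. So $P_{xy}\le C2^{-|x-y|_1}$. For the spiral, (17), (19) and continuity in the background give
$$\sum_yP_{xy}(y-x)=-\frac{c_g(\varphi)}{10}\,\frac xr+o(1)\qquad(r\to\infty).$$
Hence, for small $\gamma>0$, the function $W=e^{\gamma r}$ satisfies $PW\le(1-c)W+C\mathbf 1_{\mathcal S}$, with $\mathcal S$ finite.

Write $\|f\|_\gamma=\sup|f|/W$. We use the geometric ergodic theorem [MT, Theorem 16.0.1]: an irreducible aperiodic chain on a countable set satisfying this drift inequality has an invariant probability $\pi$ with $\pi(W)<\infty$, and
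$$\|P^nf-\pi(f)\|_\gamma\le C\varrho^n\|f\|_\gamma\qquad\text{for some }\varrho<1 .$$

On the disc $|z|\le\varrho$ we have $\operatorname{Re}\Psi\le\Psi(\varrho)<0$. The spectral mapping theorem on $\ker\pi$ gives
$$\|e^{\tau L}f-\pi(f)\|_\gamma\le Ce^{-2c\tau}\|f\|_\gamma,\qquad\pi L=0 .$$

Let $\mathfrak n=\|\xi\|_\gamma+\|\zeta-\pi(\zeta)\|_\gamma$. By part (1) and (22),
$$\|N_i\|_\gamma\le C\|\mathcal E\|_\gamma\le C\varepsilon\mathfrak n.$$
Duhamel's formula gives
$$\mathfrak n(\tau)\le C\varepsilon e^{-2c\tau}+C\varepsilon\int_0^\tau e^{-2c(\tau-\tau')}\mathfrak n(\tau')\,d\tau'.$$
By Gronwall's inequality, $\mathfrak n\le C\varepsilon e^{-c\tau}$ for small $\varepsilon$.

Since $\partial_\tau\pi(\zeta)=\pi(N_2)$, the quantity $\pi(\zeta)$ converges exponentially to
$$\vartheta=\pi(\zeta(0))+O(\varepsilon^2).$$
The inverse change of variables sends $(\xi,\zeta-\vartheta)$ to $(s,w-\vartheta)$ and is bounded in $\|\cdot\|_\gamma$. This proves part (2). ∎

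### 6.5 Proof of Theorem B(3)

Suppose that $|s|+|\nabla w|$ stays bounded away from zero at points $(x_n,\tau_n)$ with $\tau_n\to\infty$. By part (2), $|x_n|\to\infty$.

Translate in space and time, and use (19) and Arzelà–Ascoli. We obtain a perturbation of a plane wave that is defined for all $\tau\in\mathbb R$, has size at most $C\varepsilon$, and has $(s,\nabla w)\not\equiv0$.

Write it in the variables (21) for that plane wave. Then
$$E_*=\sup_\tau(\|\xi\|_\infty+\|\nabla\zeta\|_\infty)$$
satisfies $0<E_*\le C\varepsilon$, and $\|N_i\|_\infty\le CE_*^2$.

Integrating the first equation of (21) from $-\infty$ gives $\|\xi\|_\infty\le CE_*^2$. Integrating the second over $[\tau-T,\tau]$ and using Lemma 6 gives
$$\|\nabla\zeta(\tau)\|_\infty\le C\varepsilon T^{-1/2}+CT^{1/2}E_*^2 .$$
Take $T=\varepsilon/E_*^2$. Then $E_*\le C\sqrt\varepsilon\,E_*$, which is impossible for small $\varepsilon$. This completes the proof of Theorem B. ∎
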